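\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\RR{\mathbb R}
\def\T{\mathcal T}
\def\m{\mathbf m}
\let\eps=\varepsilon
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\md}{mod}

\begin{document}
\title[Linear response for ensembles of quadratic maps]{Linear response for ensembles of quadratic maps: differentiation to all orders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The physical measure of a quadratic map is not even a continuous function of the map. Wormell and Gottwald predicted that linear response reappears once the parameter is averaged against a smooth density. We prove this prediction, with response of all orders, for small holomorphic perturbations of the quadratic family in an arbitrary direction. No parameters are removed from the average: it includes all periodic windows and all depths of renormalisation. It also follows that the Lebesgue measure of the set of stochastic parameters is a $C^\infty$ function of the perturbation. The proof induces on a small critical neighbourhood and differentiates the induced quantities along topological classes, with bounds that survive intermittency and metastability.
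\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Linear response is routinely assumed for large physical systems, and it is a theorem for uniformly hyperbolic ones \cite{R1}. Yet it fails for the logistic map. Attracting cycles are dense in that family, and even along well chosen sets of stochastic parameters the response can be of square root size \cite{BBS}. The positive results of \cite{R2,BS} concern deformations inside a single topological class. See \cite{Ba} for a survey.

\bigskip

One proposed explanation is that a large system is heterogeneous, so that what is measured is an average over parameters. The idea goes back to Ershov \cite{E} and was developed by Wormell and Gottwald \cite{WG1,WG2}. If the perturbation merely shifts the parameter that is averaged, the average is a convolution and is trivially smooth. The problem is to treat perturbations in other directions. For these, \cite{WG2} gives numerical evidence and a formal argument, which consists in changing variables along the topological classes. The classes do form a lamination \cite{L2,ALM}. However, its holonomy is not absolutely continuous \cite{AM3}, and the known response results along its leaves are not uniform in the leaf.

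\bigskip

In this work we prove that the averaged response is $C^\infty$. We know of no published proof even of first order differentiability. There are two difficulties. First, the set of parameters at which the estimates fail at a given scale must be shown to be very small, in the whole family. We deduce this from Lyubich's parapuzzle bounds \cite{L3,L4}, by a uniform version of some of the exclusions of Avila and Moreira \cite{AM1}. Second, slowly mixing maps, which occur near saddle-nodes and crises, are too frequent to be discarded. Bounds in terms of a spectral gap are therefore too weak. We use instead a Markov chain with few states, whose Green function is stable whatever its mixing rate.

\bigskip

Several tools are borrowed. Response is computed through a first return map, with the normalisation postponed to the end, as is done for intermittent maps in \cite{BaS}; see also \cite{K}. Lemmas \ref{nice} and \ref{approx} adapt the backward contraction method of \cite{BRSS}. The map induced by closest precritical points is taken from \cite{Br}. The Markov chain comes from a splitting in the manner of \cite{N,KKM}, and its entrywise stability is the phenomenon studied in \cite{O}.

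\bigskip

Section \ref{setup} describes the family and defines a class of tame parameters. The results are stated in Section \ref{main}. They are proved in Section \ref{proofs}, except for the fact that most parameters are tame, which is verified in Section \ref{verify}.

\section{Setup and assumptions}\label{setup}
\subsection{The family}
Let $P_t(x)=x^2+t$, let $\T\subset[-2,1/4]$ be a compact interval, and put
$$f_{t,s}(x)=x^2+t+s\,v(t,s,x).$$
We assume that $v$ is bounded and holomorphic for $t$ near $\T$, $s$ near $0$ and $|x|<10$, and that it is real for real arguments. For small $s$ these maps are quadratic-like with range $\{|z|<4\}$. We use the following known facts.
\begin{itemize}
\item A holomorphic change of coordinate, close to the identity and depending holomorphically on $(t,s)$, makes $f_{t,s}$ even. Our observables may depend on $(t,s)$, so we assume that $f_{t,s}$ is even. For small real $s$ it has negative Schwarzian derivative.
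\item For $t\in\T$ and small complex $s$ there is a unique $h_s(t)$ near $t$ such that $f^s_t:=f_{h_s(t),s}$ is hybrid equivalent to $P_t$. The maps $h_s$ form a holomorphic motion, which is real for real $s$ \cite{DH,L2}.\footnote{These references give a holomorphic function $h(t,G)$ for the families $P_t+G$ with $G$ small and independent of $t$. Then $h_s(t)$ is the fixed point of the contraction $t'\mapsto h(t,s\,v(t',s,\cdot))$.} Put $\T_s=h_s(\T)$.
\item For fixed $t$, lifting a motion of the fundamental annulus gives a real-symmetric holomorphic motion $H_s$. It conjugates $P_t$ to $f_t^s$ off the interior of the filled Julia set.
\item For each small real $s$ and almost every $t\in\T_s$, the map $f_{t,s}$ is either \emph{regular} (it has an attracting cycle), or \emph{stochastic} (it has an absolutely continuous invariant probability) with a recurrent critical point \cite{ALM,AM2}. In both cases almost every orbit in the invariant interval $X$ equidistributes to one measure $\mu_{t,s}$ \cite{BL}.
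\end{itemize}
Let $H_s$ be a bounded holomorphic motion, and write $\ell_s(Q)=H_s(b)-H_s(a)$ for an interval $Q=(a,b)$. The Borel--Carath\'eodory inequality gives, for small $s$ and $s_0$,
\begin{equation}\label{length}
\Big|\log\frac{\ell_s(Q)}{\ell_{s_0}(Q)}\Big|\le C|s-s_0|\log\frac{C}{|\ell_{s_0}(Q)|}.
\end{equation}
We fix $s_1>0$ so small that all of the above holds for $|s|\le2s_1$, and that $h_s^{\pm1}$, $H_s^{\pm1}$ are $\frac12$-H\"older and uniformly quasisymmetric there. Constants $c,C>0$ depend only on the family and the observable, and may change from line to line.

\subsection{Renormalisation and the principal nest}\label{nest}
We write $B_R=(-R,R)$. A \emph{pullback} of an interval $W$ is a component of $f^{-n}W$ with $n\ge1$. It determines a chain of pullbacks at the times $0,\dots,n-1$. A \emph{child} of $W$ is a pullback whose chain contains $0$ at time $0$ and at no later time. An open interval is \emph{nice} if the orbit of its boundary never enters it.

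Let $\alpha$ be the smaller fixed point of $P_t$, and let $t_*=-1.543\ldots$ be the left end of the period doubling window. For $t<t_*$ put
$$I_{-1}=(\alpha,-\alpha),\qquad I_0=\{x\in I_{-1}:P_t^2(x)>-\alpha\}.$$
For $n\ge0$ let $I_{n+1}$ be the first return domain to $I_n$ that contains $0$. The intervals $I_n=(-a_n,a_n)$ are nice. The boundary of $I_{n+1}$ does not visit $I_n$ at positive times, so every pullback of $I_n$ containing $0$ lies in $I_{n+1}$.

A level $n\ge0$ is \emph{central} if the first return of $0$ to $I_n$ lies in $I_{n+1}$. The map is renormalisable exactly when all large levels are central. Let $U_0\supset U_1\supset\cdots$ consist of $I_0$ and of the intervals $I_{n+1}$ with $n$ non-central. The part of the nest from $U_l$ to $U_{l+1}$ is a \emph{cascade}. Let $V_l$ be the successor of $U_l$ in the nest, let $g_l\colon V_l\to U_l$ be the return map, and put $\gamma_l=|V_l|/|U_l|$. By \cite{L1} there is a universal $\theta<1$ such that
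\begin{equation}\label{realb}
a_0\le\theta a_{-1},\qquad \gamma_l\le\min(\theta,C\theta^l).
\end{equation}

Let $\sigma$ denote renormalisation followed by straightening, and put $t_k=\sigma^k(t)$. Let $J_0=X\supset J_1\supset\cdots$ be the restrictive intervals of $f=f_t^s$, with periods $p_k$. We use the a priori bounds \cite{MS,LS,LY,L4} in the following form. The map $f^{p_k-1}$ has uniformly bounded distortion on $f(J_k)$. If $t_k\le0$, then $f^{p_k}|J_k$ is conjugate to $P_{t_k}$, off any attracting basin, by a uniformly quasisymmetric map. This carries the nest of $P_{t_k}$ to a nest for $f$, which we call the nest of depth $k$.

\subsection{Tame parameters}\label{tame}
Let $L$ be large and put $\eps_L=e^{-L^7}$. We call $t$ \emph{$L$-tame} if it is exactly $\kappa\le L$ times renormalisable and the following hold.
\begin{itemize}
\item For each $k<\kappa$ with $t_k<t_*$, the nest of $P_{t_k}$ satisfies $a_n\ge\eps_L$ for all $n$. It also satisfies $a_n-a_{n+1}\ge\eps_L$ in all finite cascades.
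\item The last map $P_{t_\kappa}$ is of one of two types.

\emph{Regular type.} It has a fixed point whose multiplier has modulus at most $1-\eps_L$.

\emph{Stochastic type.} Its nest is infinite, and there is $n_*\ge0$ such that
\begin{gather*}
a_{n_*}\ge\eps_L,\qquad a_n-a_{n+1}\ge\eps_L\quad\text{for }n<n_*,\\
n\text{ is non-central and }a_{n+1}\le e^{-L}a_n\quad\text{for }n\ge n_*,\\
a_{n_*+n_0}\le\exp(-e^{c_0L}).
\end{gather*}
\end{itemize}
The constants $n_0$ and $c_0$ are fixed in Section \ref{verify}.

By quasisymmetry these bounds pass to $f_t^s$ for real $s$. The intervals $J_k$, and all the lengths bounded below by $\eps_L$, are then at least $e^{-L^9}$ in the original coordinate. The two upper bounds become $e^{-cL}$ and $\exp(-e^{cL})$. If $t$ is of stochastic type, then $\sum_n(a_{n+1}/a_n)^{1/2}<\infty$ by \eqref{realb}. So $f_t^s$ is stochastic, by the criterion of \cite{MN}.

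\section{Statement of the main results}\label{main}
For $\psi\colon\RR^3\to\RR$ define the ensemble average
$$A(s)=\int_{\T_s}\int\psi(t,s,x)\,d\mu_{t,s}(x)\,dt=A^{\rm reg}(s)+A^{\rm sto}(s),$$
where the two terms are the contributions of the regular and of the stochastic parameters. For non-integer $r$, $C^r$ denotes the H\"older class.

\begin{theorem}\label{thm:A}
Let $\psi\in C^r$ with $r>1$. Then $A^{\rm reg}$ and $A^{\rm sto}$ belong to $C^{r'}([-s_1,s_1])$ for every $r'<r$. In particular, $A$ is $C^\infty$ if $\psi$ is.
\end{theorem}

The theorem rests on two statements. The first says that, near a tame parameter, the physical measure has a very accurate smooth approximation. We write $\mu_t^s=\mu_{h_s(t),s}$.

\begin{theorem}\label{thm:B}
Let $\psi\in C^r$ with $r>1$, let $L$ be large, let $t\in\T$ be $L$-tame, and let $s_0\in[-s_1,s_1]$. There is a function $\Phi$ on the interval $|s-s_0|\le L^{-C}$, with $\|\Phi\|_{C^r}\le L^C$, that has the following property. Every $L$-tame $\tilde t\in\T$ with $|\tilde t-t|\le\exp(-L^C)$ has the same type as $t$, and
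$$\Big|\int\psi(h_s(\tilde t),s,x)\,d\mu^s_{\tilde t}(x)-\Phi(s)\Big|\le e^{-L}.$$
\end{theorem}

\begin{theorem}\label{thm:C}
For real $|s|\le2s_1$, the set $\{h_s(t):t\in\T\text{ is not $L$-tame}\}$ has Lebesgue measure at most $Ce^{-cL}$.
\end{theorem}

\begin{corollary}
Let $G$ be a real polynomial, and let $\rho\in C^\infty$ have compact support in $(1,4)$. Let $m_{a,s}$ be the physical measure of the unimodal map $q\mapsto aq(1-q)+sG(q)$. Then, for every smooth $\varphi$, the function
$$s\mapsto\int\rho(a)\int\varphi\,dm_{a,s}\,da$$
is $C^\infty$ near $0$.
\end{corollary}
\begin{proof}
Put $x=a(\frac12-q)$ and $t=\frac a2-\frac{a^2}4$. Absorb $\rho$ and $|da/dt|$ into $\psi$, and apply Theorem \ref{thm:A}.
\end{proof}

\begin{corollary}
The Lebesgue measure of $\{t\in\T_s:f_{t,s}\text{ is stochastic}\}$ is a $C^\infty$ function of $s\in[-s_1,s_1]$.
\end{corollary}
\begin{proof}
This measure is $A^{\rm sto}(s)$ for $\psi=1$.
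\end{proof}

\begin{remark}
The proof gives the derivatives of $A$ as limits of derivatives of finite sums. We do not claim that Ruelle's series converges after averaging.
\end{remark}

\section{Proof of the results}\label{proofs}
We prove Theorem \ref{thm:B} in Subsection \ref{pB}. In Subsection \ref{pA} we deduce Theorem \ref{thm:A} from Theorems \ref{thm:B} and \ref{thm:C}.

\subsection{Proof of Theorem \ref{thm:B}}\label{pB}
Let $f=f_t^s$, with $t$ tame and $s$ real, and write $x_j=f^j(x)$. Unless we say otherwise, $I_n$ denotes the nest of depth $\kappa$. For stochastic type we take $\delta=e^{-\Lambda}$ with any $\Lambda\ge L^{10}$. For regular type we take $B_\delta=\operatorname{int}J_\kappa$ and $\Lambda=L^{10}$.

An interval $W$ carries a hyperbolic metric, with density comparable to $1/\dist(x,\partial W)$. We use three consequences of negative Schwarzian derivative \cite[Ch.~IV]{MS} for a diffeomorphism $f^n\colon Z\to W$. It does not contract hyperbolic metrics. Its distortion over a subinterval of $W$ of hyperbolic length $d$ is at most $e^{2d}$. Finally, $|Df^n|$ attains its minimum over a closed subinterval of $Z$ at an endpoint. The first fact and the form of $f$ near $0$ give the following.
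\begin{enumerate}
\item[(K)] Let $Y$ be a child of $W$ with time $n$. If $E\subset W$ has hyperbolic measure $d$, then $Y\cap f^{-n}E$ has hyperbolic measure at most $C(\sqrt d+d)$ in $Y$.
\end{enumerate}
For stochastic type and a Lipschitz function $\varphi$ of norm at most $1$, define
$$\tau(x)=\min\{n\ge1:x_n\in B_\delta\},\qquad \hat\varphi(x)=\sum_{j<\tau(x)}\varphi(x_j),$$
$$\Psi_\delta(f,\varphi)=\int_{B_\delta}\hat\varphi\,dx\Big/\int_{B_\delta}\tau\,dx .$$

\noindent{\bf Strategy of the proof of Theorem \ref{thm:B}.}
Lemma \ref{der} bounds derivatives from below outside $B_\delta$, and this is enough for the regular type (Lemma \ref{reg}). For the stochastic type we show that $\Psi_\delta$ is close to the physical measure for suitable $\delta$ (Lemma \ref{approx}). We then show that it varies slowly with $t$ (Lemma \ref{shadow}). Last, along the topological class, it is close to a finite sum with holomorphic weights (Lemma \ref{diff}).

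\begin{lemma}\label{der}
If $x_0,\dots,x_{n-1}\notin B_\delta$, then $|Df^n(x)|\ge\exp(-\Lambda^C)$.
\end{lemma}
\begin{proof}
\emph{Step 1.} We recall an argument of Guckenheimer \cite{G}: if moreover $|x_n|\le|x_j|$ for all $j<n$, then $|Df^n(x)|\ge1$.

Splitting the orbit at its successive closest approaches, we may assume $|x_n|\le|x|\le|x_j|$ for $0<j<n$. Take the largest interval around $x$ on which these inequalities hold; for regular type, take it outside $B_\delta$. At an endpoint $y$, one of $\pm y$ is the point closest to $0$ of a repelling cycle, and $|y_n|=|y|$. So $|Df^n(y)|\ge1$, and the minimum principle applies.

\emph{Step 2.} Let $W=(-a,a)\supset B_\delta$ be a restrictive interval, or a nest interval of any depth. Let $\lambda(W)$ be the infimum of $|Df^n(x)|$ over all $n\ge0$ and $x$ with $x_0,\dots,x_{n-1}\notin W$. Enlarge $x$ to a maximal interval with this property. Each endpoint either hits $\partial W$ or lies in $\partial X$. Step 1 and the minimum principle give
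$$\lambda(W)\ge\inf_{n\ge0}|Df^n(a)|.$$
Call the intervals $J_k$, $I_{-1}$ and $U_l$ of all depths \emph{marked}. By \eqref{realb}, at most $C\Lambda$ of them contain $B_\delta$. Let $W^+$ be the smallest marked interval strictly larger than $W$. Splitting the orbit of $a$ at its last visit to $W^+$ gives
\begin{equation}\label{lam}
\lambda(W)\ge c\,\delta\,\lambda(W^+)\inf\{|Df^n(a)|:n\ge0,\ f^n(a)\in W^+\}.
\end{equation}
If $W$ is $J_k$ or $I_{-1}$, the visits to $W^+$ occur at a single repelling periodic point. If $W=I_0$, there are none at positive times. In these cases the last infimum is $1$.

Otherwise $W=I_n$ lies in the cascade starting at $W^+=U_l=I_m$. Up to sign, the visits are $g_l^j(a_n)=a_{n-j}$ with $j<n-m$. Step 1 gives $|Dg_l(a_n)|\ge c\delta$. For $j\ge2$, the map $g_l^{j-1}$ sends $(a_n,a_{n-2})$ diffeomorphically onto $(a_{n-j+1},a_{n-j-1})$. The two gaps in this image are at least $e^{-L^9}$. Comparing hyperbolic metrics gives $|Dg_l^{j-1}(a_{n-1})|\ge ce^{-L^9}$.

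Since $\lambda(J_0)=1$, iteration of \eqref{lam} gives $\lambda(W)\ge e^{-C\Lambda^2}$. This settles the regular type.

\emph{Step 3.} For stochastic type, let $I_{n+1}\subset B_\delta\subset I_n$. Suppose that $x\in I_n\setminus B_\delta$ first returns to $I_n$ at time $m$. The pullback of $I_{n-1}$ along $x_1,\dots,x_m$ is diffeomorphic, and it does not contain $f(a_n)$. As $a_{n-1}-a_n\ge\delta$, we get
$$|Df^m(x)|\ge c\delta^2/\dist(x,\partial I_n).$$
So every such return has derivative at least $c\delta^2$. The derivative is at least $1$ if the return starts within $c\delta^2$ of $\partial I_n$.

Now split the given orbit. Its first entry to $I_n$ has derivative at least $1$. The returns up to the last visit at distance more than $c\delta^2$ from $\partial I_n$ do not contract the hyperbolic metric of $I_n$. Together they contribute at least $c\delta^2$, and so do the remaining returns. The final segment contributes at least $c\delta\lambda(I_n)$.
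\end{proof}

\begin{lemma}\label{reg}
Let $t$ be of regular type, and let $\tilde t\in\T$ satisfy $|\tilde t-t|\le\exp(-L^C)$. Then $\tilde f=f^s_{\tilde t}$ is regular and $|\mu_{\tilde t}^s(\varphi)-\mu_t^s(\varphi)|\le e^{-2L}$.
\end{lemma}
\begin{proof}
Let $x\in J_\kappa$ be the attracting point, of period $p$, and let $\lambda$ be the bound in Lemma \ref{der}. The intervals $f^jJ_\kappa$, $0<j<p$, have disjoint interiors and lengths at least $c\lambda\delta^2$. For $1\le i\le j\le p$, bounded distortion gives
$$|Df^{j-i}(x_i)|\le\lambda^{-2}|Df^{p-1}(x_1)|\le C\lambda^{-2}\delta^{-1}.$$
Hence some $D=\exp(L^C)$ bounds $p$, $1/\eps_L$ and all these derivatives, including those with $i=0$.

Let $R=D^{-10}$, and take $\tilde t$ so close to $t$ that $|\tilde f-f|\le R^2$. For complex $z$ with $|z-x|\le R$, induction on $j\le p$ gives
$$|\tilde f^j(z)-x_j-Df^j(x)(z-x)|\le CD^4R^2.$$
So $\tilde f^p$ maps this disc strictly into itself. The resulting attracting cycle stays within $2DR$ of the orbit of $x$.
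\end{proof}

From now on $t$ is of stochastic type. Let $\lambda$ be the bound of Lemma \ref{der} for $B_{\delta/4}$, and put $\varrho=\lambda\delta/4$. That bound also holds just outside $X$, where $f$ is expanding.

\begin{lemma}\label{escape}
\emph{(a)} If $x_0,\dots,x_{n-1}\notin B_{\delta/2}$, then $f^n$ maps an interval around $x$ diffeomorphically onto $(x_n-\varrho,x_n+\varrho)$. This interval avoids $B_{\delta/4}$ before time $n$.

\emph{(b)} There is $T\le\exp(\Lambda^C)$ such that $|\{x\in X:\tau(x)>n\}|\le Ce^{-n/T}$.
\end{lemma}
\begin{proof}
(a) Take the largest interval around $x$ that avoids $B_{\delta/4}$ before time $n$. Each of its two sides has an iterate of length at least $\delta/4$. So the $n$-th image of each side has length at least $\varrho$.

(b) Let $Q$ be an interval avoiding $B_{\delta/4}$ before time $n$, with outer thirds $Q_1$ and $Q_2$. For $x,y$ on the same side of $0$,
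$$\frac{Df(x)Df(y)}{(f(x)-f(y))^2}-\frac1{(x-y)^2}=-\frac1{(x+y)^2}+O(s)\le-c.$$
Integrate over $f^jQ_1\times f^jQ_2$ and sum over $j<n$. The sum telescopes and gives $\sum_j|f^jQ_1||f^jQ_2|\le C$. Thus $n\le C(\lambda|Q|)^{-2}$.

Apply this to the interval in (a). For $n\ge T_0=C(\lambda\varrho)^{-2}$ its length is at most $\varrho/10$, so $|Df^n(x)|\ge2$.

It follows that any interval $Q\subset X$ first meets $B_{\delta/2}$ at a time $n\le CT_0\log(C/|Q|)$. By (a), the distortion of $f^n|Q$ is at most $C\varrho^{-4}$. So $f^n$ sends into $B_\delta$ a subinterval of relative length $c\delta\varrho^4$. Choose an integer $b$ of size $C\delta^{-1}\varrho^{-4}$. Every $b$-adic interval of generation $k\ge1$ then contains one of generation $k+1$ that enters $B_\delta$ by time $CkT_0\log b$. This gives the exponential bound for the entry time counted from time $0$. Taking a preimage under $f$ costs only a square root.
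\end{proof}

\begin{lemma}\label{nice}
For each $R\le e^{-3L^9}$ there is a nice symmetric interval $W$, with $B_R\subset W\subset B_{2R}$, whose children $Y_1\supset Y_2\supset\cdots$ satisfy
$$|Y_1|\le e^{-cL}R,\qquad |Y_{i+1}|\le|Y_i|/2.$$
\end{lemma}
\begin{proof}
Let $a_{n+1}\le R\le a_n$ with $n\ge n_*$. A pullback of $B_R$ containing $0$ lies in a pullback of $I_n$ with the same time. The latter is either a child or a subset of $I_{n+2}$. By (K), the pullback of $B_R$ has half-length at most
\begin{equation}\label{bc}
\max\big(a_{n+2},\,Ca_{n+1}\sqrt{R/a_n}\big)\le\eps^2R,\qquad\text{where }\eps=e^{-cL}.
\end{equation}

We claim that for $R\le\eps a_{n_*}$ every pullback $Z$ of $B_R$ that meets $B_R$ has length at most $C\eps R$. We use induction on its time, and pull back $B_{R/\eps}$ along the same orbit. If the chain contains $0$ at a positive time, that element lies in $B_R$ by \eqref{bc}, and the induction hypothesis applies. If it contains $0$ only at time $0$, we use \eqref{bc} directly. Otherwise $Z$ has hyperbolic length at most $C\eps$ in an interval not containing $0$, which again gives the claim.

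Fix a large constant $K$, and let $\Omega_n=\bigcup_{j=1}^nf^{-j}B_{KR}$. We show by induction that every component $Z$ of $\Omega_n$ meeting $B_{KR}$ has length at most $C\eps KR<R$. Let $j\ge1$ be the first time at which $f^jZ$ meets $B_{KR}$. Then $f^jZ$ is a connected subset of $B_{KR}\cup\Omega_{n-j}$, so it lies in $B_{2KR}$. The claim now applies to $Z$.

Let $W$ be the component of $B_R\cup\bigcup_n\Omega_n$ containing $0$. It is nice, it lies in $B_{2R}$, and it contains every pullback of $B_{KR}$ that meets it. Pull back $B_{KR}$ along a first return to $W$. The resulting interval lies in $W$, and its chain avoids $0$ at positive times. So, by (K), every return domain has hyperbolic length at most $CK^{-1/2}$ in $W$.

The iterate that maps $Y_i$ to $W$ sends $Y_{i+1}$ into a return domain. Hence (K) gives $|Y_{i+1}|\le CK^{-1/4}|Y_i|$. The bound on $Y_1$ is \eqref{bc}.
\end{proof}

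\begin{lemma}\label{approx}
There is $C_1>1$ with the following property. If no $a_n$ lies in $[\exp(-\Lambda^{C_1}),\delta^{1/3}]$, then $|\mu_t^s(\varphi)-\Psi_\delta(f,\varphi)|\le C\sqrt\delta$.
\end{lemma}
\begin{proof}
Let $\mu_N$ be the average of the first $N$ images of normalised Lebesgue measure on $X$. Then $\mu_N\to\mu=\mu_t^s$.

Let $W\supset B_{2R}$ be a nice interval. A pullback of $W$ is either diffeomorphic, or its chain passes through a child $Y$, of time $n_Y$. This splits the restriction of $\mu_N$ to $B_R$ as $\mu_N'+\mu_N''$. The density of $\mu_N'$ is constant up to a factor $1+O(R/|W|)$, and for $E\subset B_R$
\begin{equation}\label{split}
\mu_N'(E)\le C\frac{|E|}{|W|}\mu_N(W),\qquad \mu_N''(E)\le\sum_Y\mu_N(Y\cap f^{-n_Y}E).
\end{equation}

We first prove that, for $R\le\delta$ and $E\subset B_R$,
\begin{equation}\label{apriori}
\mu_N(E)\le\delta^{-1/2}w(R,E),\qquad w(R,E)=R^{1/2}\big(1+\log(2R/|E|)\big)^{-2}.
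\end{equation}
Let $M$ be the supremum of $\mu_N(E)/w(R,E)$. It is finite, because $0$ is a regular value of each $f^j$ and $|f^{-j}E|\le C_j|E|^{2^{-j}}$. Put $M'=\max(M,\delta^{-1/2})$.

Take $W$ from Lemma \ref{nice} at scale $KR$, where $K$ is a large constant. Since $\mu_N(W)\le M'|W|^{1/2}$, the first bound in \eqref{split} is at most $CK^{-1/2}M'w(R,E)$. By (K), the set $Y\cap f^{-n_Y}E$ has relative measure at most $(|E|/2R)^{1/2}$ in $Y$. So the second bound is at most
$$4M\,w(R,E)\sum_Y(|Y|/R)^{1/2}\le C(Ke^{-cL})^{1/2}M\,w(R,E).$$
Thus $M\le M'/2$, which proves \eqref{apriori}. The estimate passes to $\mu$, first for open sets and then for Borel sets.

Now take $R=\delta$ and $W$ at scale $\sqrt\delta$. Passing to a limit gives $\mu|B_\delta=\mu'+\mu''$. By hypothesis $W\subset I_n$ for some $n$ with $a_{n+1}<\exp(-\Lambda^{C_1})$. All children of $W$ lie in $I_{n+1}$, so $\mu''(B_\delta)\le C(a_{n+1}/\delta)^{1/2}$.

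Put $T'=T^2/\delta$. By \eqref{apriori} and Lemma \ref{escape}(b),
$$\int\tau\,d\mu''\le T'\mu''(B_\delta)+C\sum_{j\ge T'}(T/j)^2\le C\delta,$$
provided $C_1$ is large. Almost every orbit enters $B_\delta$, so Kac's formula gives
$$\mu(\varphi)=\int_{B_\delta}\hat\varphi\,d\mu'+O(\delta),\qquad 1=\int_{B_\delta}\tau\,d\mu'+O(\delta).$$
The density of $\mu'$ is constant up to a factor $1+O(\sqrt\delta)$, and $|\hat\varphi|\le\tau$. The lemma follows.
\end{proof}

\begin{lemma}\label{shadow}
Let $\tilde t$ also be $L$-tame of stochastic type, with $|\tilde t-t|\le\exp(-\Lambda^C)$. Then $\tilde f=f_{\tilde t}^s$ satisfies $|\Psi_\delta(\tilde f,\varphi)-\Psi_\delta(f,\varphi)|\le C\delta$.
\end{lemma}
\begin{proof}
We may assume $\|\tilde f-f\|_{C^1}\le\eps=\exp(-\Lambda^{C'})$, with $C'$ much larger than the exponents in Lemmas \ref{der} and \ref{escape}. Put $N=\eps^{-1/100}$. Let $E$ be the set of $x\in B_\delta$ such that
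$$|x|\ge\eps^{1/8},\qquad\tau(x)\le N,\qquad\dist(x_j,\partial B_\delta)\ge\eps^{1/2}\ \text{ for }j\le\tau(x).$$
By Lemma \ref{escape}(a), the values $x_1$ for which the last condition fails at some time $1\le j\le N$ form a set of measure at most $CN\eps^{1/2}/\varrho$. Hence $|B_\delta\setminus E|\le C\eps^{1/8}$.

For $x\in E$, pull the point $x_{\tau(x)}$ back by $\tilde f$ along the itinerary of $x$. The differences $e_j$ between the two orbits satisfy
$$Df(x_j)e_j=e_{j+1}+O(\eps+e_j^2),\qquad e_{\tau(x)}=0.$$
Backward induction and Lemma \ref{der} give $|e_j|\le CN\eps/\lambda$ for $j\ge1$, and then $|e_0|\le\eps^{3/4}$.

So $\tilde x=x+e_0$ lies in $B_\delta$ and has the same return time as $x$. The map $x\mapsto\tilde x$ is injective, with derivative $1+O(\eps^{1/2})$. The two Birkhoff sums differ by $O(\eps^{1/2})$. By Lemma \ref{escape}(b), the complements of $E$ and of its image contribute $O(N\eps^{1/8})$. Thus the numerators of the two ratios differ by at most $\delta^2$, and so do the denominators. Both denominators are at least $2\delta$.
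\end{proof}

The next two lemmas provide the Markov chain. Let $z_0>z_1>\cdots\to0$ be the closest precritical points. Thus $f^{S_k}(z_k)=0$, and $(0,z_k)$ contains no precritical point of order at most $S_k$. Put $b_k=f^{S_k}(0)$, and define
$$F(x)=f^{S_k}(x)\qquad\text{for }z_{k+1}<|x|<z_k.$$
Intervals are written without regard to the order of their endpoints. The map $f^{S_k}$ sends $(0,z_k)$ diffeomorphically onto $(0,b_k)$. We have $|b_k|>z_k$, because all cycles are repelling.

The point $f^{S_k}(z_{k+1})$ is the precritical point of least order in $(0,b_k)$. It is therefore some $\pm z_{k'}$, and it separates $F(x)$ from $b_k$. By induction, $F^j$ extends near $x$ to a diffeomorphism from a subinterval of $\pm(0,z_k)$ onto $(0,b_i)$, where $i$ is the index used at the last step.

\begin{lemma}\label{dich}
There is $\eta>0$ such that, if $z_k\in J_\kappa$ and $z_{k+1}<|x|<z_k$, then
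$$|F(x)|\le(1-\eta)|b_k|\qquad\text{or}\qquad|F(x)|\ge(1+\eta)|x|.$$
\end{lemma}
\begin{proof}
The statement is preserved by quasisymmetric conjugacy. So we may take $f=P_t$ non-renormalisable, and $x>0$. Write $z,S,b$ for $z_k,S_k,b_k$, and set $U_{-1}=I_{-1}$, $V_{-1}=I_0$. Suppose that both inequalities fail. Then
$$x<z<|b|\le(1+3\eta)x.$$
Note that $b\in U_l$ implies $z\in V_l$, since $[-z,z]$ then lies in a pullback of $U_l$.

Suppose first that $z\notin V_{-1}$, so that $|b|\ge|\alpha|$. If $k=0$, then $|b|/z=\sqrt{|t|}>1.2$. If $k\ge1$, then $b^2-z^2\ge\alpha^2-z_1^2=\sqrt{|t|}-|\alpha|>0.2$. Both are impossible for small $\eta$.

So let $l\ge-1$ be the largest index with $z\in V_l$. Then $b\notin U_{l+1}$. By \eqref{realb}, the interval $(0,b)$ has bounded hyperbolic length in $U_l$. Pull $U_l$ back along the critical orbit from time $S$.

Suppose that this pullback is a child. Then $f^{S-1}$ has bounded distortion on $f(0,z)$. This gives $|b-F(x)|\ge c|b|$, a contradiction for small $\eta$.

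Otherwise the chain contains $0$ at a positive time. That element is not contained in $U_{l+1}$, since then $z$ would lie in $V_{l+1}$. So it is one of the nest intervals of the cascade, and $U_{l+1}\ne V_l$. In particular $0=f^S(z)\in g_l(V_l)$.

Write $U_{l+1}=I_n$. Then $g_l$ maps $(0,a_n)$ onto an interval that contains $0$, and whose endpoints are $g_l(0)\in I_{n-1}$ and a point of $\partial I_{n-1}$. As $I_{n-1}\subset V_l$, the map $g_l$ is there $x^2$ followed by a map of bounded distortion. So $g_l$ has a zero $y$ with $0<y\le(1-c)a_n$. Its order is less than $S$, whence $z<y\le(1-c)|b|$. This is again a contradiction.
\end{proof}

Fix a constant $\eta'$ much smaller than $\eta$. Partition $J_\kappa\setminus B_\delta$ into at most $C\Lambda$ intervals $W$ with $c\delta\le|W|\le\eta'\dist(W,0)$. We call them \emph{states}. A \emph{block} of time $n$ is an interval $Z$ on which $f^n$ is monotone and which is of one of two kinds.
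\begin{itemize}
\item A \emph{final} block: $\tau=n$ on $Z$.
\item A \emph{renewal} block: $\tau>n$ on $Z$, the image $f^nZ=W$ is a state, and the branch extends diffeomorphically onto the concentric interval $100W$.
\end{itemize}

\begin{lemma}\label{blocks}
There is $D\le\exp(\Lambda^C)$ with the following property. Every interval $Q\subset J_\kappa$ with $|Q|\ge\exp(-e^\Lambda)$ has a partition into intervals of length at least $|Q|/D$, in which blocks of time at most $D$ have total length at least $c|Q|$.
\end{lemma}
\begin{proof}
By Lemma \ref{escape}(b) we can choose $N\le\exp(\Lambda^C)$ as follows: the set $E$ of non-precritical points $x$ in the middle third of $Q$ with $\tau(x)\le N$ has measure at least $|Q|/4$. Let $Z_n(x)$ be the interval of monotonicity of $f^n$ containing $x$. For $x\in E$, let $n_1$ be the first time at which $|Z_{n_1}(x)|<|Q|/3$. The intervals $Z_n(x)$ with $x\in E$ and $1\le n\le\min(n_1,N)$ number at most $6N$.

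We assign to each $x\in E$ a time $n(x)\le\tau(x)$. If $\tau(x)\le n_1$, put $n(x)=\tau(x)$. Otherwise $Z_{n_1}(x)\subset Q$, and its endpoints are precritical. If $m_0$ is the smaller of their orders, then $f^{m_0}$ maps this interval onto some $\pm(0,z_k)$. Write $F^j(x_{m_0})=x_{m_j}$. Stop at the first $j\ge1$ for which either $m_j\ge\tau(x)$, or the $j$-th step satisfies the first inequality of Lemma \ref{dich}. Put $n(x)=\min(m_j,\tau(x))$.

For $j\ge1$ before stopping, the numbers $|x_{m_j}|\ge\delta$ grow by a factor $1+\eta$ at each step. So we stop at some $j\le C\Lambda$. Between consecutive times $m_i$, the orbit copies the critical itinerary. Hence $Z_{n(x)}(x)$ is determined by $Z_{n_1}(x)$, by $n(x)$ and by the times $m_i<n(x)$. There are therefore at most $N^{C\Lambda}$ possible pairs $(n(x),Z_{n(x)}(x))$.

Next we define an interval $Q_x\subset Q$ containing $x$. Write $n=n(x)$. For $0<i<n$ the interval $f^iZ_n(x)$ does not contain $0$. So the points of $Z_n(x)$ sent into $B_\delta$ by $f^i$ form an interval adjacent to an end of $Z_n(x)$.

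If $n=\tau(x)$, then $Q_x=Q\cap Z_n(x)\cap\{\tau=n\}$ is an interval, and it is a final block.

If $n<\tau(x)$, then $f^n$ maps a subinterval of $Q$ around $x$ diffeomorphically onto the $\eta|x_n|$-neighbourhood of $x_n$. Let $W\ni x_n$ be a state, and let $Q_x$ be the corresponding preimage of $3W$. Either the preimage of $W$ is a renewal block, or $\tau<n$ throughout the preimage of one outer third of $3W$. In the second case that preimage is a union of at most $N$ final blocks. In both cases blocks fill a quarter of $Q_x$.

From the finitely many intervals $Q_x$, select disjoint ones of total length at least $|E|/2$. We obtain at most $\exp(\Lambda^C)$ disjoint blocks of total length at least $|Q|/32$.

Finally, apply this construction to the middle third of $Q$ in place of $Q$. Discard the blocks shorter than $|Q|/D$. Of the rest keep every second one, choosing the parity with the larger total length. These blocks and the gaps between them form the required partition.
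\end{proof}

\begin{lemma}\label{diff}
Let $s_0\in[-s_1,s_1]$, and normalise the motion so that $H_{s_0}$ is the identity. There are finitely many points $x$, and holomorphic functions $m_x$ on the disc $|s-s_0|<\Lambda^{-C}$, with $\sum_x|m_x|\le3$, such that for real $s$ in this disc
$$\Big|\Psi_{H_s(\delta)}(f_t^s,\varphi)-\sum_xm_x(s)\varphi(H_sx)\Big|\le C\delta.$$
\end{lemma}
\begin{proof}
States and blocks refer to $f=f_t^{s_0}$. All the intervals used below have length at least $\exp(-\Lambda^C)$. By \eqref{length}, for any given $C'$ we can therefore shrink the disc to radius $\Lambda^{-C}$ so that
\begin{equation}\label{rel}
\ell_s(Q)/|Q|=1+O(\Lambda^{-C'})
\end{equation}
for all of them. In particular $H_s(\delta)\in[\delta/2,2\delta]$ for real $s$.

For real $s$, let $u(Q)$ be the mean of $\hat\varphi$ over $H_sQ$, computed for $f_t^s$ and $H_sB_\delta$. By Lemma \ref{escape}(b) we may enlarge $D$ so that $D\ge1/\delta$ and all the corresponding means of $\tau$ are at most $D$. Put $M=D^4$.

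\emph{One round.} Partition $Q$ by Lemma \ref{blocks}, and cut each part into $M$ equal cells $q$. Put $w_q=\ell_s(q)/\ell_s(Q)$. If $q$ lies in a block of time $n$, pick $x\in q$ and define the reward
$$R_q=\sum_{j<n}\varphi(H_sx_j).$$
We define weighted moves from $Q$ as follows.
\begin{itemize}
\item If $q$ is not in a block, continue at $q$ with weight $w_q$.
\item If $q$ is in a final block, collect $R_q$ and stop, with weight $w_q$.
\item If $q$ is in a renewal block $Z$ with $f^nZ=W$, collect $R_q$ and jump to $W$ with weight
$$w_q'=\frac12\,\frac{\ell_s(Z)}{\ell_s(Q)}\,\frac{\ell_s(f^nq)}{\ell_s(W)},$$
and continue at $q$ with weight $w_q-w_q'$.
\end{itemize}
The weights are holomorphic in $s$, and their sum is identically $1$. At $s_0$ we have $w_q'/w_q\in[\frac14,\frac34]$, by the distortion bound. So all weights are positive at $s_0$, and by \eqref{rel} they vary by factors $1+O(\Lambda^{-C'})$. The total weight of continuing is at most $1-c$.

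For real $s$, we claim that $u(Q)$ equals the weighted sum, over all moves, of the reward plus the value of $u$ at the destination, up to an error $O(D/M)$. First, the Birkhoff sum of length $n$ has variation $O(D)$ on a block. Replacing it by $R_q$ on each cell therefore costs $O(D/M)$. Second, on a renewal block consider the pullback of normalised Lebesgue measure on $H_sW$. For this measure, the mean of the part of $\hat\varphi$ from time $n$ on is exactly $u(W)$. Its density is constant on each cell up to a factor $1+O(1/M)$. This proves the claim.

\emph{The chain.} Start from a state or from $B_\delta$. Run rounds until a jump or a stop occurs, and force a stop after $N=\lceil C\log M\rceil$ rounds. The forced stops have total weight at most $1/M$. All cells that occur have length at least $c\delta(DM)^{-N}\ge\exp(-\Lambda^C)$, so Lemma \ref{blocks} applies to them.

Let $\mathsf P_{ij}(s)$ be the total weight of jumping from $i$ to $j$. Let $\mathsf e_i(s)$ be the total weight of stopping, and let $\mathsf b_i(s)$ be the weighted reward. Then
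\begin{equation}\label{rows}
\sum_j\mathsf P_{ij}+\mathsf e_i=1,
\end{equation}
and for real $s$ we have $u=\mathsf b+\mathsf Pu+O(ND/M)$.

For $\varphi=1$ we have $\mathsf b\ge\frac12$, so $u\ge\frac14+\mathsf Pu$. Hence $\mathsf G=(1-\mathsf P)^{-1}=\sum_n\mathsf P^n$ has row sums at most $4D$. For general $\varphi$ it follows that
$$u=\mathsf G\mathsf b+O(ND^2/M)=\mathsf G\mathsf b+O(\delta).$$

\emph{Complex $s$.} By \eqref{rows}, the matrix-tree theorem \cite{Ch} applies to $1-\mathsf P$. It expresses the determinant and the cofactors as sums, with non-negative coefficients, of products of at most $C\Lambda$ of the numbers $\mathsf P_{ij}$ and $\mathsf e_i$. Each of these numbers is a sum of products of at most $N$ weights. So
$$\mathsf G_{ij}(s)=\mathsf G_{ij}(s_0)\big(1+O(\Lambda N\Lambda^{-C'})\big).$$
Take $C'$ large. The entry of $\mathsf G\mathsf b$ at $B_\delta$ is then a finite sum $\sum_x\tilde m_x(s)\varphi(H_sx)$, where
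$$\tilde m_x(s_0)>0,\qquad|\tilde m_x(s)/\tilde m_x(s_0)-1|\le\tfrac12.$$
Put $m_x=\tilde m_x/\sum_y\tilde m_y$. Since the mean of $\tau$ is at least $1$, these functions have the stated properties.
\end{proof}

\begin{proof}[Conclusion of the proof of Theorem \ref{thm:B}]
Lemma \ref{reg} shows that $t$ and $\tilde t$ have the same type. For regular type, let $\Phi(s)$ be the mean of $\psi(h_s(t),s,\cdot)$ over the attracting cycle of $f_t^s$. The points of this cycle are bounded holomorphic functions of $s$, so Lemma \ref{reg} finishes this case.

For stochastic type, put $\Lambda_1=L^{11}$ and $\Lambda_{i+1}=\Lambda_i^{C_1+2}$ for $i\le2n_0$. Call $\Lambda_i$ \emph{free} for $t$ if, at $s=0$, no number $\log(1/a_n)$ lies in $[\Lambda_i/10,\Lambda_i^{C_1+1}]$. These intervals are disjoint. We have $\log(1/a_{n_*})\le L^9$ and $\log(1/a_{n_*+n_0})\ge e^{cL}$. So at most $n_0$ of the $2n_0+1$ scales fail to be free.

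The maps $H_s^{\pm1}$ are $\frac12$-H\"older. Hence, at a free scale, Lemma \ref{approx} applies for every real $s$ and every $\delta$ within a factor $2$ of $e^{-\Lambda_i}$.

The parameters $t$ and $\tilde t$ have a common free scale. Lemmas \ref{approx} and \ref{shadow} at that scale give $|\mu_{\tilde t}^s(\varphi)-\mu_t^s(\varphi)|\le e^{-2L}$. Now apply Lemmas \ref{approx} and \ref{diff} at one fixed scale that is free for $t$, and put
$$\Phi(s)=\sum_xm_x(s)\,\psi(h_s(t),s,H_sx).$$
Cauchy's estimates give $\|\Phi\|_{C^r}\le L^C$ on the interval of half the radius.
\end{proof}

\subsection{Proof of Theorem \ref{thm:A}}\label{pA}
Fix $L$ and $s_0$. Cut $\T$ into equal intervals $Q$, of length comparable to, and at most, the number $\exp(-L^C)$ in Theorem \ref{thm:B}. In each $Q$ that contains an $L$-tame parameter of stochastic type, choose one such parameter. Let $\Phi_Q$ be the function that Theorem \ref{thm:B} attaches to it. For real $|s-s_0|\le L^{-C}$, Theorems \ref{thm:B} and \ref{thm:C} give
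$$A^{\rm sto}(s)=\sum_Q\Phi_Q(s)\,|h_s(Q)|+O(e^{-cL}).$$
By \eqref{length}, $|h_s(Q)|$ extends holomorphically to a disc of radius $L^{-C}$ around $s_0$, with modulus at most $2|h_{s_0}(Q)|$. So the sum has $C^r$ norm at most $L^C$.

Glue these sums, for different $s_0$, with a smooth partition of unity at scale $L^{-C}$. We obtain functions $A_L$ on $[-s_1,s_1]$ with
$$\|A_L\|_{C^r}\le L^C,\qquad\|A_L-A^{\rm sto}\|_{C^0}\le Ce^{-cL}.$$
By interpolation, $\|A_{L+1}-A_L\|_{C^{r'}}$ decays exponentially for every $r'<r$. Hence $A^{\rm sto}\in C^{r'}$. The argument for $A^{\rm reg}$ is the same. \qed

\section{Verifying the assumptions for most quadratic parameters}\label{verify}
Here we prove Theorem \ref{thm:C}. We first recall what is needed about the parapuzzle.

Suppose that the boundary of a Jordan disc $\mathbf Y_t$ moves holomorphically over a parameter disc $\Omega$. A \emph{diagonal} of $\mathbf Y$ is a proper holomorphic section $\xi(t)\in\mathbf Y_t$ with winding number one. Extend the motion to the plane. Then every leaf in $\mathbf Y$ meets $\xi$ exactly once. The resulting \emph{holonomy}, from the base fibre to $\Omega$, is a homeomorphism. Its dilatation at a point is at most that of the motion at the corresponding parameter \cite[Lemma 2.1]{ALS}.

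The interval $[-2,t_*)$ lies in a single Misiurewicz wake $O$. Let $t$ be a point of this interval for which $U_l$ and $V_l$ are defined. The following facts hold with uniform constants.
\begin{enumerate}
\item[(P1)] \cite[\S3]{L3} The intervals $U_l\supset V_l$ are the real traces of puzzle pieces $\mathbf U_l\supset\mathbf V_l$, and $g_l\colon\mathbf V_l\to\mathbf U_l$ is quadratic-like. The parameter $t$ lies in a real-symmetric parapuzzle piece $\Delta_l$, and distinct pieces of level $l$ are disjoint. Over $\Delta_l$ there is a holomorphic motion of the boundaries of $\mathbf U_l$, of its return domains, and of their pullbacks by non-central branches. The critical value $g_l(0)$ is a diagonal of $\mathbf U_l$. Put $\Pi_l=\{t\in\Delta_l:g_l(0)\in\mathbf V_l\}$.
\item[(P2)] (\cite[Theorems II and III]{L1} and \cite[Theorem A]{L3}.) The map $g_l$ is $z^2$ followed by a map of bounded distortion, and
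$$\md(\mathbf U_l\setminus\mathbf V_l)\ge c(l+1),\quad\md(\Delta_l\setminus\Delta_{l+1})\ge c,\quad\md(\Delta_l\setminus\Pi_l)\ge c.$$
\item[(P3)] (\cite[\S3.6]{L3} and \cite[\S3]{ALS}.) Suppose that $l=0$, or that $l\ge1$ and $U_l\ne V_{l-1}$. Let $\mathbf Y$ be, respectively, the critical puzzle piece of depth two, or $\mathbf U_{l-1}$. Then $\Delta_l$ lies in a parapuzzle piece $\Omega$ over which $\partial\mathbf Y$ and $\partial\mathbf U_l$ move holomorphically and $g_l(0)$ is a diagonal of $\mathbf Y$. In the second case $\Omega\subset\Pi_{l-1}$. In the first case $\Omega\subset O$, the curve $\partial\mathbf Y$ moves over a neighbourhood of $\overline O$, and $\md(\mathbf Y\setminus\mathbf U_0)\ge c$ throughout $O$.
\item[(P4)] \cite[Lemma 2.2]{ALS} There is $d_0>0$ with the following property. If a holomorphically moving set has hyperbolic diameter less than $d_0$ in $\mathbf Y_t$ for all $t\in\Omega$, then its holonomy image has bounded hyperbolic diameter in $\Omega$.
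\item[(P5)] \cite[Theorem 1.5 of the arXiv version]{L4} On each window of $k$-fold renormalisation, the map $\sigma^k\colon\sigma^{-k}[-2,0]\to[-2,0]$ is quasisymmetric, with a constant independent of $k$ and of the window.
\end{enumerate}

We use holonomy in the following form. Let $\xi$ be a diagonal over $\Omega$, and let $w$, $b$ be distinct leaves that meet it at $t_w$, $t_b$. Suppose that $t$, $t_w$, $t_b$ lie at bounded hyperbolic distance from one another. Then, for $\eps\le1$,
\begin{equation}\label{hol}
|\xi(t)-w(t)|\le\eps|b(t)-w(t)|\quad\Longrightarrow\quad|t-t_w|\le C\eps^c|t_b-t_w|.
\end{equation}
Indeed, take $t$ as base point. The inverse holonomy is uniformly quasiconformal on a hyperbolic ball with a definite margin around the three parameters. It is therefore uniformly quasisymmetric on a smaller ball containing them.

Let $\m$ be the pullback of normalised Lebesgue measure by a quasisymmetric map of $[-2,0]$, whose constant is at most a fixed bound. For intervals $Q'\subset Q$ we then have $\m(Q')\le C(|Q'|/|Q|)^c\,\m(Q)$.

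\begin{lemma}\label{excl}
There are $l_0\ge1$ and $\omega>0$ such that each of the following sets of parameters $t<t_*$ has $\m$-measure at most $Ce^{-cL}$.
\begin{enumerate}
\item[(a)] For some $l$, we have $\gamma_l\le e^{-L}$ and $g_l(0)\in V_l$.
\item[(b)] For some $l\ge l_0$, we have $U_l=V_{l-1}$, $U_{l+1}=V_l$ and $\gamma_l\le e^{-L}$, and $g_l(0)$ lands in $V_l$ after at most $\gamma_l^{-\omega}$ returns to $U_l$.
\item[(c)] For some $l$, we have $|V_l|\ge e^{-L^5}$ and $g_l(0)\in V_l$, and one of the following holds: the cascade starting at $U_l$ is finite and has a gap $a_n-a_{n+1}\le\eps_L$, or $g_l$ has a fixed point with multiplier in $[1-\eps_L,1]$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) We claim that the real parameters in $\Delta_l$ with $|g_l(0)|\le\eps|U_l|$ lie in an interval of length $C\eps^c|\Delta_l\cap\RR|$.

Suppose that $l\ge1$ and $U_l=V_{l-1}$. Then $g_{l-1}(0)$ lies in a landing domain that is mapped onto $U_l$ with bounded distortion. Apply \eqref{hol} over $\Delta_{l-1}$ with $\xi=g_{l-1}(0)$. Take for $w$ the preimage of $0$ in the landing domain, and for $b$ one of its real endpoints. The hypothesis on hyperbolic distances holds by (P2).

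Otherwise use (P3). The set $\partial\mathbf Y\cup\{0\}$ moves over a larger disc, in which $\Omega$ has bounded hyperbolic diameter. So this motion has a uniformly quasiconformal holonomy onto $\Omega$. For all parameters in $\Omega$, the piece $\mathbf U_l$ stays within a bounded hyperbolic distance of $0$ in $\mathbf Y$. Hence $\Delta_l$ has bounded hyperbolic diameter in $\Omega$. Now apply \eqref{hol} to the motion of $\partial\mathbf Y\cup\partial\mathbf U_l\cup\{0\}$ over $\Omega$, with $\xi=g_l(0)$, $w=0$ and $b\in\partial U_l$. This proves the claim.

Sum over the pieces of level $l$. The parameters with $g_l(0)\in V_l$ and $e^{-j-1}<\gamma_l\le e^{-j}$ have measure at most $Ce^{-cj}$. By \eqref{realb}, only levels $l\le Cj$ occur. Summing over $l$ and over $j\ge L$ proves (a).

(b) Since $U_l=V_{l-1}$, each return domain of $\mathbf U_l$ is a preimage under $g_{l-1}$ of a landing domain to $\mathbf V_{l-1}$. It is therefore surrounded in $\mathbf U_l$ by an annulus of modulus at least $\frac12\md(\mathbf U_{l-1}\setminus\mathbf V_{l-1})$. By (P2) and the $\lambda$-lemma, this modulus is at least $cl$ throughout $\Delta_l$. Choose $l_0$ so large that, for $l\ge l_0$, (P4) applies to these domains. Choose it also so that the non-central branches expand the hyperbolic metric of $U_l$ by a factor at least $2$.

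Fix $i\ge1$, and consider a word of $i$ non-central branches. Its domain is mapped univalently onto $\mathbf U_l$. The corresponding parameter piece has bounded hyperbolic diameter in $\Delta_l$, by (P4). Apply \eqref{hol}, taking for $w$ the preimage of $0$ in the domain and for $b$ the farther real endpoint. It shows that landing in $V_l$ after this word, with $\gamma_l\le e^{-j}$, confines $t$ to a subinterval of relative length $Ce^{-cj}$ of the real trace of the piece.

For fixed $l$ and $i$ the pieces are disjoint. So this event has measure at most $Ce^{-2\omega j}$, for some $\omega>0$. Sum over $i\le e^{\omega(j+1)}$, $l\le Cj$ and $j\ge L$.

(c) Fix a piece $\Delta_l$ containing such a parameter, and put $g=g_l$. Change the sign of the coordinate, if necessary, so that $g$ has a minimum at $0$. Let $y_1,y_2$ be the fixed points of $g\colon\mathbf V_l\to\mathbf U_l$. The functions
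$$\Theta_1=(y_1-y_2)^2,\qquad\Theta_2=(g(0)+y_1)(g(0)+y_2)$$
are bounded and holomorphic on $\Delta_l$.

We first show that one of them is very small at our parameter. Write $g(z)-z=(z-y_1)(z-y_2)u(z)$. By (P2), $|g(z)-z|\ge ce^{-L^5}$ on $\partial\mathbf V_l$. Since $u$ has no zeros, $|u|\ge ce^{-L^5}$ on $\mathbf V_l$. Also $|Dg(y_1)-1|=|y_1-y_2||u(y_1)|$. So in the case of a multiplier close to $1$ we get $|\Theta_1|\le e^{-L^7/3}$.

In the case of a small gap, $g(a_{n+1})=a_n$ shows that $a_{n+1}$ is within $C(\eps_Le^{L^5})^{1/2}$ of a fixed point, say $y_1$. If $y_1$ is not real, then $y_2=\bar y_1$, and $\Theta_1$ is small. If $y_1$ is real, write $U_{l+1}=I_m$. Then $y_1\in I_m$, $g(0)\le y_1$ and $g(0)\in I_{m-1}\setminus I_m$. Hence
$$y_1<a_m\le-g(0)\le a_{m-1}\le a_n,$$
and $\Theta_2$ is small. In all cases $\min_i|\Theta_i|\le e^{-L^7/3}$.

Next we show that neither function is small on all of $\Pi_l$. By Harnack's inequality and (P2), $|V_l|\ge e^{-CL^5}$ for all real parameters in $\Pi_l$. There we also have $|Dg(x)|\le C|x|/|V_l|^2$. So a real fixed point $\beta$ with multiplier at least $1$ satisfies $|\beta|\ge e^{-CL^5}$. At the parameter where $g(0)=0$ we have $\Theta_1=\beta^2$. At the saddle-node parameter of $g$ we have $y_1=y_2=\beta>g(0)>0$, so $\Theta_2\ge\beta^2$.

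Uniformise $\Delta_l$ by the unit disc, with $0$ corresponding to a real point of $\Pi_l$. By (P2), $\Pi_l$ corresponds to a subset of a fixed smaller disc. By Jensen's formula, $\Theta_i$ has at most $CL^5$ zeros in an intermediate disc. Divide out these zeros and apply Harnack's inequality. We get $|\Theta_i|\ge e^{-CL^6}$ on $\Pi_l$, outside the discs of radius $e^{-L}$ around the zeros.

By Koebe's theorem, the parameters in (c) are therefore covered by $CL^5$ intervals of relative length $Ce^{-L}$ in $\Delta_l\cap\RR$. Sum over the pieces and over $l\le CL^5$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Let $E_L\subset[-2,0]$ be the union of the three sets in Lemma \ref{excl} and of the $e^{-L}$-neighbourhoods of $-3/4$ and $t_*$.

Extend $h_s$ to a uniformly quasisymmetric map of $\RR$. In each window of depth $k$, transport Lebesgue measure to $[-2,0]$ by $\sigma^k\circ h_s^{-1}$. By (P5), this gives, after normalisation, a measure $\m$ to which Lemma \ref{excl} applies. So for each $k$ the set $h_s\{t:t_k\in E_L\}$ has measure at most $Ce^{-cL}$.

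We also have $\m((-3/4,0])\ge c$, and the corresponding parameters are not renormalisable any further. So the parameters that are more than $L$ times renormalisable have an image of measure at most $Ce^{-cL}$.

Remove these parameters, those with $t_k\in E_L$ for some $k\le L$, and those with $t>1/4-e^{-L}$. Remove also the parameters that are neither regular nor critically recurrent; their image is a null set. It remains to check that every other $t\in\T$ is $L$-tame.

Consider the nest of $P_{t_k}$, where $t_k<t_*$. We have $a_0\ge e^{-CL}$. By (K),
\begin{equation}\label{half}
a_{n+2}/a_{n+1}\le C(a_{n+1}/a_n)^{1/2}.
\end{equation}
Suppose that $I_n$ belongs to the cascade starting at $U_l$ and contains $g_l(0)$. Then
\begin{equation}\label{inside}
a_n\ge c\gamma_l^2|U_l|.
\end{equation}
Otherwise the bound $|Dg_l(x)|\le C|x||U_l|/|V_l|^2$ would make $g_l$ a contraction of $B_{2a_n}$ into itself. This is impossible, as $\partial I_n$ is eventually mapped to $\alpha$.

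Let $l_*\le\infty$ be the first $l$ with $\gamma_l\le e^{-L^2}$. By \eqref{realb}, at most $CL^2$ cascades come before it. In a cascade with $l<l_*$, \eqref{inside} bounds from below all the intervals except the last one. If $l+1<l_*$, then \eqref{half} bounds the last one too. So all these intervals, and all $V_l$ with $l<l_*$, have length at least $e^{-CL^4}$. By (c) and \eqref{realb}, the gaps in the finite cascades with $l<l_*$ are at least $\eps_L$.

Suppose that $l_*<\infty$. By (a) and \eqref{half}, we have $\gamma_l\le e^{-L}$ and $U_{l+1}=V_l$ for $l_*\le l\le l_*+l_0+1$. From the last of these indices on, (b) applies. It shows that the landing domain containing $g_l(0)$ has hyperbolic length at most $2^{-\gamma_l^{-\omega}}$ in $U_l$. By (K),
$$\gamma_{l+1}\le C\,2^{-\gamma_l^{-\omega}/2}.$$
Together with (a), this continues the induction for all larger $l$. In particular $t_k$ is not renormalisable, so $k=\kappa$.

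Write $U_{l_*}=I_n$. Put $n_*=n-1$ if $n\ge1$ and $a_n\le e^{-L}a_{n-1}$, and put $n_*=n$ otherwise. Then the conditions for stochastic type hold, with $n_0=l_0+4$ and $c_0=\omega/2$.

It follows that $l_*=\infty$ at every depth $k<\kappa$, which gives the first condition of Subsection \ref{tame}. If $t$ is not regular, then \eqref{realb} forces $l_*<\infty$ at depth $\kappa$, and $t$ is of stochastic type.

Finally let $t$ be regular. The multiplier is at least $-1+ce^{-L}$, because $t_\kappa\notin E_L$. It is also at most $1-\eps_L$. If the last renormalisation is primitive, this follows from (c). If it is a doubling, it follows from $t_{\kappa-1}\le-3/4-e^{-L}$. If $\kappa=0$, it follows from $t\le1/4-e^{-L}$. So $t$ is of regular type.
\end{proof}

\end{document}
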